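\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\En}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cs}{cs}

\title{Non-smoothable orientable surfaces of every positive genus in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

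\begin{document}
\begin{abstract}
For every $g\geq1$, we show that the $4$-sphere contains infinitely many non-smoothable orientable surfaces of genus $g$. The obstruction comes from instantons on a topological manifold that is smooth away from finitely many points. The fundamental group of the surface exterior is used to keep the curvature away from these points.
\end{abstract}
\maketitle

\section{Introduction}

A locally flat surface in a smooth $4$-manifold is \emph{smoothable} if an ambient isotopy carries it to a smooth surface. The theorems of Freedman~\cite{Freedman} and Donaldson~\cite{Don83} quickly led to non-smoothable surfaces in $S^2\times S^2$ and $\C P^2$~\cite{Kuga,Rudolph}. Those examples are detected by their genus and homology class, so they have no analogue in $S^4$. Whether $S^4$ contains a non-smoothable surface was Question~4.32 on the K3 list~\cite{K3}, and Conway and Galvin recently found the first examples~\cite{ConwayGalvin}.

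Their surfaces are non-orientable, and the proof depends on this: the double branched cover has to be definite, whereas for an orientable surface it has signature zero. We treat orientable surfaces of positive genus.

\begin{theorem}\label{thm:Main}
For every $g\geq1$, there are infinitely many pairwise inequivalent non-smoothable connected orientable surfaces of genus $g$ in $S^4$. The exterior of each of them admits no smooth structure.
\end{theorem}

In particular, these surfaces are not smooth for any smooth structure on $S^4$.

\subsection{Further context and comparisons}
Close up the exterior of a genus $g$ surface with $S^1\times H_g$, where $H_g$ is a handlebody. The result has Euler characteristic $2g$, and its signature and Kirby--Siebenmann invariant vanish. When $b_1\geq1$, as in our examples, its $d$-fold covers have $b^+=b^-\geq gd$. So Rochlin's theorem, Donaldson's theorem and the $10/8$ inequality say nothing about it or its finite covers. Its infinite cyclic cover has $b^+=\infty$, so Taubes' end-periodic theory~\cite{Taubes} does not apply to it either. Getting around this positive part of the intersection form is the main task of the paper.

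Several ingredients have a history. Hillman used surgery to construct topological $2$-knots with finite commutator subgroup~\cite{Hillman}, and $\rho$-invariants of hypersurfaces were studied by Ruberman~\cite{Ruberman} and Weinberger~\cite{Weinberger}. The use of $\rho$-invariants in instanton dimension counts goes back to Fintushel and Stern~\cite{FS}. Instantons on the product of a lens space and a line were studied by Furuta~\cite{Furuta} and Austin~\cite{Austin}. We cut down a moduli space by cohomology classes as Donaldson does in~\cite{Don86}, and our analysis on periodic ends follows Taubes; see also Taniguchi~\cite{Taniguchi}. Kato~\cite{Kato} has a different approach to instantons on manifolds of exponential growth.

\subsection{Outline of the proof}
Section~\ref{sec:Surfaces} constructs a $4$-manifold $E$ with boundary $S^1\times S^2$ and fundamental group $\Z_3\rtimes\Z$. It resembles the exterior of the $2$-twist spun trefoil, but has a large $\rho$-invariant. Next, take two \emph{injective} homomorphisms $\iota_0,\iota_1$ from the free group on $y_1,\dots,y_k$ to the free group on $a_1,\dots,a_r$, and let $K$ be the $2$-complex of the presentation
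\begin{equation}\label{eq:K}
\big\langle t,a_1,\dots,a_r \;\big|\; t\,\iota_0(y_j)\,t^{-1}=\iota_1(y_j),\ j=1,\dots,k\big\rangle .
\end{equation}
A \emph{thickening} of $K$ is a compact oriented PL $5$-manifold $W$ that is a regular neighbourhood of $K$. Remove from $\partial W$ a neighbourhood of a loop representing $t$, and set
\[
X(W):=\big(\partial W\sm S^1\times \mathring B^3\big)\cup_{S^1\times S^2}E .
\]
We will prove the following.

\begin{theorem}\label{thm:precise}
For every thickening $W$ of a complex as in~\eqref{eq:K}, the closed $4$-manifold $X(W)$ is not smoothable.
\end{theorem}

Suppose that $X=X(W)$ is smooth. Let $Z$ be the double cover of $E\cup S^1\times B^3$, a fake $S^1\times L(3,1)$. Section~\ref{sec:Defects} transplants an arbitrarily large piece of an infinite cover of $X$ into $Z$. This smooths $Z$ away from finitely many points, at which we stabilise. We call the stabilised regions \emph{defects}. They can be placed arbitrarily far from the double cover of $E$, while their local types stay in one finite list.

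Section~\ref{sec:Charge} uses that $K$ is aspherical and $2$-dimensional. It shows that the part of the charge of an instanton that lies near $E$ is almost an integer. An instanton of charge one that is visible near $E$ is therefore almost flat at the defects. For such connections, Section~\ref{sec:Instantons} cancels the contribution of the defects to $b^+$ by adding parameters to the anti-self-duality equation. In Section~\ref{sec:Proof}, a mod $3$ count of ends forces an instanton to break along the non-trivial flat connection. The large $\rho$-invariant makes this impossible.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
For each $n\geq0$, Proposition~\ref{prop:Surfaces} gives a surface $F_n\subset S^4$ of genus $g$ whose exterior becomes some $X(W)$ when $S^1\times H_g$ is attached. Homeomorphisms of $3$-manifolds are isotopic to diffeomorphisms, so a smooth structure on the exterior would give one on $X(W)$. This contradicts Theorem~\ref{thm:precise}. By uniqueness of normal bundles~\cite[\S9.3]{FQ}, $F_n$ is not smoothable. The knot group of $F_n$ has at least $3^n$ homomorphisms to the symmetric group $S_3$, so infinitely many of the $F_n$ are inequivalent.
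\end{proof}

\begin{remark}
The manifold $X(W)$ has zero signature and Kirby--Siebenmann invariant, and its Euler characteristic $2(k-r)$ can be any even integer. It becomes smoothable after connected sum with enough copies of $S^2\times S^2$. Such summands correspond to trivial relations in~\eqref{eq:K}, so the injectivity hypothesis cannot be dropped.
\end{remark}

\subsection*{Organisation}
Section~\ref{sec:Surfaces} builds the surfaces. Sections~\ref{sec:Defects} and~\ref{sec:Charge} construct the defects and prove the charge estimate. Section~\ref{sec:Instantons} sets up the moduli spaces, and Section~\ref{sec:Proof} proves Theorem~\ref{thm:precise}. Appendix~\ref{sec:Appendix} adapts the standard analysis to our equation.

\subsection*{Conventions}
Manifolds are oriented, and topological unless stated otherwise. Submanifolds are locally flat. Connections are $SU(2)$-connections. The \emph{charge} of a connection $A$ on a region $V$ is $\kappa(V)=\frac1{8\pi^2}\int_V\Tr(F_A\wedge F_A)$. The constant $C$ may change from line to line.

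\section{The surfaces}\label{sec:Surfaces}

This section constructs $E$, computes its $\rho$-invariant, and produces the surfaces $F_n$.

\subsection{A fake twist spun knot}

\begin{construction}\label{con:E}
Let $L$ be $+3$-surgery on the torus knot $T(2,17)$, and let $\nu\colon\pi_1(L)\to\Z_3$ be the abelianisation. The associated $3$-fold cover is $+1$-surgery on a knot in the Brieskorn sphere $\Sigma(2,3,17)$. It is a homology sphere, so $\ker\nu$ is perfect.

The strong inversion of the knot gives an orientation-preserving involution of $L$ that has fixed points and acts by $-1$ on $H_1(L)$. Let $L^\circ$ be the complement of an invariant open ball, and let $E_0$ be the mapping torus of the involution on $L^\circ$. Then $\partial E_0=S^1\times S^2$, and $\pi_1(E_0)$ maps with perfect kernel onto
\[
\Gamma:=\Z_3\rtimes\langle t\rangle .
\]
Here $t$ is the class of the boundary circle. It acts by $-1$ and normally generates $\Gamma$.

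Since $\Gamma$ is virtually cyclic, it is good, and the plus construction~\cite[Theorem~11.1A]{FQ} applies. It gives a compact $4$-manifold $E$ with $\pi_1(E)=\Gamma$, and a cobordism rel boundary from $E_0$ to $E$. This cobordism deformation retracts to $E$, and the inclusion of $E_0$ is a $\Z[\Gamma]$-homology equivalence.

Let $E'\subset Z$ be the connected double covers of $E\subset E\cup S^1\times B^3$. They have fundamental group $H:=\Z_3\times\langle t^2\rangle$. The cobordism yields a degree one $\Z[H]$-homology equivalence
\[
f\colon L\times S^1\to Z,\qquad f(L^\circ\times S^1)\subset E'.
\]
Throughout, a hat denotes the infinite cyclic cover associated with $H\to\langle t^2\rangle$. Thus $\pi_1(\wh Z)=\Z_3$.
\end{construction}

We regard $\Z_3$ as a subgroup of $U(1)$, and write $\nu$ for all the resulting characters. If $Y$ is a closed $3$-manifold over $B\Z_3$, then $3Y$ bounds a $4$-manifold $P$ over $B\Z_3$. Writing $\sigma_\nu$ for the twisted signature, set
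\[
\rho(Y):=\tfrac13\big(\sigma_\nu(P)-\sigma(P)\big).
\]
This is independent of $P$, which may be smooth or topological.

\begin{lemma}\label{lem:rho}
If $Y\subset Z$ is a closed $3$-manifold dual to a generator of $H^1(Z;\Z)$, then $|\rho(Y)|>11$.
\end{lemma}
\begin{proof}
The Levine--Tristram signature of $T(2,17)$ at $e^{2\pi i/3}$ is $-12$. The surgery formula \cite[Lemma~3.1]{CassonGordon}, \cite[Theorem~3.6]{Gilmer} gives $|\rho(L)|\geq12-\frac13$.

Let $\mathcal W$ be the cobordism from $L\times S^1$ to $Z$. Transversality~\cite[\S9.5]{FQ} gives a cobordism $V\subset\mathcal W$ from $\pm L$ to $Y$, whose lift cuts $\wh{\mathcal W}$ into two halves $\mathcal W_\pm$. Use complex coefficients, either untwisted or twisted by $\nu$. In both cases $H_2(\wh{\mathcal W})=H_2(L)=0$. By Mayer--Vietoris, $H_2(V)$ is the sum of the kernels of the two maps $H_2(V)\to H_2(\mathcal W_\pm)$. Both kernels are isotropic, so $\sigma(V)=\sigma_\nu(V)=0$. Hence $\rho(Y)=\pm\rho(L)$.
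\end{proof}

\subsection{Realising $X(W)$ by a surface}

\begin{proposition}\label{prop:Surfaces}
For $g\geq1$ and $n\geq0$, there is an orientable surface $F_n\subset S^4$ of genus $g$ such that the union of its exterior with $S^1\times H_g$ is a manifold $X(W)$ as in Theorem~\ref{thm:precise}. The knot group of $F_n$ has at least $3^n$ homomorphisms to $S_3$.
\end{proposition}
\begin{proof}
In the free group on $a,b$, put $w_j=a^jba^{-j}$. On the free group with basis $x_1,\dots,x_g,y_1,y_2$, define
\[
\iota_0(x_i)=\iota_1(x_i)=w_{i+3},\quad \iota_0(y_1)=w_1,\quad\iota_1(y_1)=aw_1,\quad\iota_0(y_2)=w_3,\quad\iota_1(y_2)=bw_3 .
\]
The $w_j$ are freely independent, so $\iota_0$ is injective. For $\iota_1$, take a path $v_0,\dots,v_{g+3}$ of $a$-edges. Add a $b$-loop at each $v_j$ with $j\geq4$, a $b$-edge from $v_2$ to $v_1$, and a path labelled $ba^3b$ from $v_0$ to $v_3$. This graph immerses in the rose, and the immersion induces $\iota_1$. So $\iota_1$ is injective.

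Now add $n$ pairs of generators $c,d$ to both free groups. Let $\iota_0$ fix them, and set $\iota_1(c)=d$ and $\iota_1(d)=c^{-1}d$. Both maps remain injective.

Write $\pi_1(S^1\times H_g)=\langle t\rangle\times\langle x_1,\dots,x_g\rangle$. To the top of $S^1\times H_g\times[0,1]$, attach $5$-dimensional $1$-handles for $a,b$ and each $c,d$. Then attach $2$-handles for the relations $x_i=w_{i+3}$, and for the relations in~\eqref{eq:K} that come from $y_1,y_2$ and each $c,d$. Call the result $W$. Cancelling the $1$-handles $x_i$ leaves a $2$-handlebody with presentation~\eqref{eq:K}, so $W$ is a thickening of $K$.

Glue $D^2\times H_g$ to $W$ along $S^1\times H_g\times\{0\}$. This kills $t$, and gives a $2$-handlebody $B$ on a balanced presentation of the trivial group. The homotopy sphere $\partial B$ contains the surface $F_n:=\{0\}\times\partial H_g$, whose exterior is the complement of $S^1\times H_g$ in $\partial W$. Replace a neighbourhood of a loop representing $t$ in this exterior by $E$. Since $t$ normally generates $\Gamma$, the ambient manifold is still simply-connected with Euler characteristic $2$. It is therefore $S^4$~\cite{Freedman}. This proves the first assertion.

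The knot group surjects onto $\pi_1(X(W))=\pi_1(W)*_{\langle t\rangle}\Gamma$. The map $\Gamma\to\Gamma/\langle t^2\rangle=S_3$ extends to this group in at least $3^n$ ways: send $a,b$ to $1$, each $c$ to any element of $\Z_3$, and the corresponding $d$ to its inverse.
\end{proof}

\section{Smoothings with distant defects}\label{sec:Defects}

From now on we assume, for a contradiction, that $X=X(W)$ is smooth, and we fix a Riemannian metric on it. This section uses that structure to smooth $Z$ away from defects of bounded complexity.

\begin{notation}
Let $X_H\to X$ be the cover corresponding to $H\subset\pi_1(W)*_{\langle t\rangle}\Gamma$. By Bass--Serre theory, $X_H=E'\cup_{S^1\times S^2}O$ with $\pi_1(O)=\langle t^2\rangle$. We write $d$ for the distance to $E'$, and $V_N:=\{d\leq N\}\subset X_H$.
\end{notation}

\begin{definition}
A \emph{model} is a smoothing $U$ of $\R^4\#Q$, where $Q$ is closed, simply-connected and of signature zero, together with the following data:
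\begin{itemize}
\item compact connected smooth $4$-dimensional submanifolds $D_0\subset D_1\subset D$ of $U$ with connected complements, each in the interior of the next;
\item a Riemannian metric on $D$.
\end{itemize}
We require that the interior of $D_0$ contain the summand $Q$, and that $\pi_1(D_0)\to\pi_1(D_1)$ be trivial. Since $U$ is simply-connected and has one end, such data always exist. Copies of $D$ will be called \emph{defects}.
\end{definition}

\begin{proposition}\label{prop:Defects}
There is a finite list of models with the following property. For every $N$, there is a closed smooth Riemannian $4$-manifold $Z_N$ such that:
\begin{enumerate}
\item $Z_N$ is obtained from $Z$ by replacing finitely many disjoint open balls with models from the list, which keep their smooth structures and the metrics on their defects;
\item the complement of these models contains an isometric copy of $V_N$, in which $E'$ is the given submanifold of $Z$.
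\end{enumerate}
\end{proposition}

We use the following fact twice. A closed $4$-manifold with $\pi_1=\Z$ and $\chi=0$ is homeomorphic to $S^1\times S^3$~\cite[Theorem~10.7A]{FQ}. Since homotopy implies isotopy for loops, disjoint generating loops in it have neighbourhoods of the form $S^1\times(\text{ball})$.

\begin{lemma}\label{lem:Cover}
There is a finite cover $X'\to X$, with $t^2\in\pi_1(X')$, that is homeomorphic to the boundary of a thickening $W'$ of an aspherical $2$-complex $K'$.

Let $\mathfrak s$ be the smoothing of $X'$ given by the PL structure of $\partial W'$, and pull it back to $O$. Then every compact subset of $X_H$ has a neighbourhood that embeds in $Z$, by a map extending the identity of $E'$, in such a way that $\mathfrak s$ extends to a smoothing of $Z\sm E'$.
\end{lemma}
\begin{proof}
Killing the $a_i$ retracts $\pi_1(X)$ onto $\Gamma$. Let $X'$ be the $6$-fold cover associated with $\pi_1(X)\to\Gamma\to S_3$. It consists of three copies of the double cover of $\partial W\sm S^1\times\mathring B^3$ and one cover of $E$. By the fact above, the latter is $S^1\times(S^3\sm\text{three balls})$.

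Every homeomorphism of $S^1\times S^2$ is isotopic to a PL one that extends over $S^1\times B^3$. Hence $X'\cong\partial W'$, where $W'$ is $S^1\times B^4$ with three copies of the double cover of $W$ attached. This is a thickening of the complex $K'$ obtained from $S^1\times(\text{tripod})$ by attaching the double cover of $K$ along each of the three boundary circles. Like $K$, the complex $K'$ is a graph of graphs with $\pi_1$-injective attaching maps, so it is aspherical.

The cover $K_\infty$ of $K'$ corresponding to $\langle t^2\rangle$ is a graph of trees, and its underlying graph has a single cycle. Choose a finite connected subgraph containing the cycle. Over its edges choose finite subtrees of the edge trees. Over its vertices choose finite subtrees containing the images of these. Letting the choices grow, we exhaust $K_\infty$ by finite subcomplexes $K_j\simeq S^1$. Let $W_j\subset W_\infty$ be the corresponding regular neighbourhoods.

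The manifold $\partial W_\infty$ is the $3$-fold cover of $X_H$, and it contains three copies of $O$. Fix one of them. Any compact part of it lies in $\partial W_j$ once $j$ is large. We have $\pi_1(\partial W_j)=\Z$ and $\chi(\partial W_j)=0$. The hypersurface $\partial O=S^1\times S^2$ carries this fundamental group, so it separates $\partial W_j$.

Cap off both sides with $S^1\times B^3$. By van Kampen's theorem both results have $\pi_1=\Z$, and hence $\chi\geq0$. Their Euler characteristics add up to zero, so both vanish. By the fact above, the side $O_j$ that contains the given part of $O$ is homeomorphic to $S^1\times B^3$. Thus $E'\cup O_j\cong Z$. Since $O_j$ lies in a PL $4$-manifold, $\mathfrak s$ extends over it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Defects}]
An \emph{almost smoothing} is a smoothing of the complement of a finite set. Every compact $4$-manifold has an almost smoothing that extends the smoothing of its boundary~\cite[\S8.2]{FQ}. It follows that an almost smoothing given near a closed subset of a closed $4$-manifold extends to the whole manifold: remove a compact neighbourhood with smooth boundary, and smooth the rest.

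Choose small closed topological balls $B_i'\subset\mathring B_i$ in $X'$, for $i=1,\dots,m$, such that the $B'_i$ cover $X'$. Let $\mathfrak s_0$ be the smoothing lifted from $X$. Inductively choose almost smoothings $\mathfrak s_i$ of $X'$ with
\[
\mathfrak s_i=\mathfrak s_{i-1}\ \text{ near }X'\sm\mathring B_i,\qquad\quad \mathfrak s_i=\mathfrak s\ \text{ near }B_1'\cup\dots\cup B_i' .
\]
By induction, the two requirements agree near the intersection of these closed sets, so $\mathfrak s_i$ exists. Note that $\mathfrak s_m=\mathfrak s$.

We now carry out these changes on $O$, one layer at a time. Let $\Delta$ exceed the diameters of all lifts of the $B_i$. Start with $\mathfrak s_0$. At step $i$, replace $\mathfrak s_{i-1}$ by $\mathfrak s_i$ on every lift of $B_i$ that lies in $\{d\geq N+(i+1)\Delta\}$. After step $i$ the structure equals $\mathfrak s_i$ on $\{d\geq N+(i+2)\Delta\}$, so the next step makes sense. The outcome is an almost smoothing of $X_H$. It is the given smoothing on $\{d<N+2\Delta\}$, and it is $\mathfrak s$ outside a compact set. By Lemma~\ref{lem:Cover}, it induces an almost smoothing of $Z$ that contains $V_N$.

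All singular points project to one finite subset of $X'$, namely the union of the singular sets of the $\mathfrak s_i$. Fix small disjoint open balls around the points of this subset. On a lift of one of these balls, the structure depends only on which of the boundedly many nearby lifts of the $B_i$ were changed. The singular points therefore have disjoint neighbourhoods, missing $V_N$, that belong to a finite list of smoothings of $\R^4\sm\{0\}$. This list is independent of $N$.

For each member of the list, choose a compact connected neighbourhood of $0$ with smooth boundary. If its Kirby--Siebenmann invariant is non-zero, take the connected sum with $*\C P^2\#\overline{\C P}{}^2$. After adding enough copies of $S^2\times S^2$, it is smoothable rel boundary~\cite[\S8.6]{FQ}. This turns each member into a model. Inserting the models gives $Z_N$. Finally, extend the metrics on $V_N$ and on the defects arbitrarily.
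\end{proof}

\section{The charge near $E'$}\label{sec:Charge}

This section proves the estimate that keeps instantons away from the defects. The idea is that a connection of small curvature is close to one pulled back from a $2$-complex, where the Chern--Simons form vanishes.

\begin{proposition}\label{prop:Charge}
There is a constant $C$ such that the following holds for all large $N$. Let $A$ be an anti-self-dual connection on $\wh V_N$ of charge at most $2$. Assume that, in suitable trivialisations over the two ends, $A$ tends exponentially in $C^1$ to the product connection. Then there is a region $V$ with $\wh V_{N/2}\subset V\subset\wh V_N$ such that $\kappa(V)$ is within $C/N$ of an integer. This remains true, with the same $C$, if the metric is changed inside $\wh E'$.
\end{proposition}
\begin{proof}
Fix a smooth triangulation of $X$, and lift it to all covers. By Lemma~\ref{lem:Cover}, there is a map $X'\to K'\to X'$ that induces the identity on $\pi_1$ and has image in the $2$-skeleton. Approximate it by a smooth map. Then compose with a smooth map, homotopic to the identity, that pushes a neighbourhood of the $2$-skeleton into the $2$-skeleton. The lift to the universal cover is a smooth $\pi_1(X')$-equivariant map
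\[
\varphi\colon\widetilde X\to\widetilde X,\qquad\operatorname{rank}d\varphi\leq2 .
\]
Cover $X'$ by finitely many balls. Over their lifts, choose equivariantly smooth families of paths from $x$ to $\varphi(x)$. By cocompactness, there is a $c\geq1$ such that any two of these paths from $x$ bound a disc of area at most $c$ in the ball $B(x,c)$. We also take $c$ larger than the diameters of the simplices. Since $\wh O$ lifts homeomorphically to $\widetilde X$, we may regard these data as defined in $\wh X_H$ wherever $d>c$.

By the pigeonhole principle, there is an $\ell\in[N/2,N-4c]$ such that the shell $\{|d-\ell|\leq4c\}$ carries charge at most $C/N$. Let $V$ be the union of the $4$-simplices that meet $\{d\leq\ell\}$. For a $3$-simplex $\beta$ of $\partial V$, let $m_\beta$ be the supremum of $|F_A|$ within distance $c$ of $\beta$. The small-energy estimate for anti-self-dual connections~\cite[\S2.3]{DK} and bounded geometry give
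\begin{equation}\label{eq:Shell}
\sum_\beta m_\beta^2\leq C/N .
\end{equation}

Cut $A$ off far along both ends, so that it descends to a finite cyclic cover of $V_N$. This changes $\kappa(V)$ and the sum in~\eqref{eq:Shell} arbitrarily little. We may therefore assume that $V$ is compact. The bundle is trivial, since the base is not closed. With $\cs(A)=\Tr(A\wedge dA+\frac23A^3)$, we have $8\pi^2\kappa(V)=\int_{\partial V}\cs(A)$.

Near $\beta$, parallel transport along each family of paths gives an isomorphism $u_i$ from the bundle to its pullback by $\varphi$. Holonomy is controlled by curvature, so $|\nabla u_i|\leq Cm_\beta$ and $|u_i-u_j|\leq Cm_\beta$. View the $u_i$ as quaternionic linear maps, average them with an equivariant partition of unity, and normalise. This gives a single isomorphism $u$ near $\partial V$ with $|\nabla u|\leq Cm_\beta$. Thus $u^*\varphi^*A=A+b$, where $|b|\leq Cm_\beta$ and $|F_{A+b}|\leq Cm_\beta$ on $\beta$. By~\eqref{eq:Shell},
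\[
\Big|\int_{\partial V}\cs(A+b)-\cs(A)\Big|=\Big|\int_{\partial V}\Tr\Big(b\wedge(F_A+F_{A+b})-\tfrac13b^3\Big)\Big|\leq C/N .
\]
Modulo $8\pi^2\Z$, the integral of $\cs(A+b)$ over the cycle $\partial V$ equals that of $\varphi^*\cs(A)$. This $3$-form is zero, because $d\varphi$ has rank at most $2$.
\end{proof}

\section{Instantons in the presence of defects}\label{sec:Instantons}

This section modifies the anti-self-duality equation on $\wh Z_N$ so that the summands $Q$ no longer contribute to its deformation theory. It then rules out the solutions along which an instanton could break.

\subsection{The equation}

\begin{construction}
For each model, choose closed $2$-forms $\omega_i,\omega_i^*$, for $1\leq i\leq b^+(Q)$, supported in the interior of $D_0$, with
\[
\int\omega_i\wedge\omega_j=0,\qquad\int\omega_i\wedge\omega^*_j=\delta_{ij}.
\]
This is possible because $Q$ has signature zero.

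Write $\theta$ for the trivial connection. By the slice theorem, a connection on $D_0$ that is close to $\theta$ modulo gauge has a representative $\theta+a$ with $a$ small, $d^*a=0$ and $*a|_{\partial D_0}=0$. This \emph{Coulomb gauge} is unique up to a constant gauge transformation.

Fix a small $\eta>0$. A \emph{configuration} $(A,s)$ on $\wh Z_N$ consists of a connection $A$ that has such a gauge on every copy of $D_0$, together with, for each defect, adjoint sections $s_i$ over $D_0$ that are constant in this gauge. On every defect we require
\[
\|a\|_{L^2_4(D_0)}+|s|<\eta .
\]
Set $\Phi=\sum s_i\omega_i$, summed over all defects, and $G=F_A-\Phi$. A configuration is a \emph{solution} if
\begin{equation}\label{eq:ASD}
G^+=0 .
\end{equation}
Its \emph{energy} on a region $V$ is $\En(V)=\frac1{8\pi^2}\int_V|G|^2$. The equation is gauge invariant. Outside the copies of $D_0$ it is the usual anti-self-duality equation, and there energy equals charge.
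\end{construction}

\begin{lemma}\label{lem:Local}
There are $\eta,\varepsilon,C>0$, depending only on the list of models, such that every solution satisfies the following on every defect $D$.
\begin{enumerate}
\item If $\En(D)\leq\varepsilon$, then $\|a\|_{L^2_5(D_0)}+|s|\leq C\,\En(D)^{1/2}$.
\item $|\kappa(D)-\En(D)|\leq\frac12\En(D)$.
\item The linearisation of~\eqref{eq:ASD} over $D_0$ maps onto $L^2_3(D_0;\Lambda^+\otimes\mathfrak{su}(2))$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, $C$ and $\varepsilon$ do not depend on $\eta$, provided $\eta$ is small. Write $\|G\|$ for the $L^2$ norm on $D$.

Suppose $\En(D)\leq\varepsilon$. Then $\|F_A\|_{L^2(D)}\leq\|G\|+C|s|$ is small. The curvature satisfies the elliptic system $d_AF_A=0$, $F_A^+=\Phi^+$. Interior estimates in Coulomb gauges bound $F_A$ and its covariant derivatives on $D_1$ by $C(\|G\|+|s|)$. Loops in $D_0$ contract in $D_1$, so the holonomies around generators of $\pi_1(D_0)$ differ from the identity by at most the same amount. Patching local gauges and applying the slice theorem gives
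\[
\|a\|_{L^2_5(D_0)}\leq C(\|G\|+|s|).
\]
On the other hand, $s_i=\int(da+a\wedge a-G)\wedge\omega_i^*$, and the first term integrates to zero. So $|s|\leq C\|G\|+C\eta\|a\|_{L^2_5}$. For small $\eta$, these two inequalities prove (1).

Since $G$ is anti-self-dual, $\Phi$ is closed and $\int\Tr(\Phi\wedge\Phi)=0$, we have
\[
8\pi^2\big(\kappa(D)-\En(D)\big)=2\int\Tr(F_A\wedge\Phi)=2\int\Tr(a\wedge a\wedge\Phi).
\]
The right side is always bounded by $C\eta^3$. By (1), it is bounded by $C\eta\,\En(D)$ when $\En(D)\leq\varepsilon$. This gives (2) for small $\eta$.

The operator $d^+\colon L^2_4(D_0)\to L^2_3(D_0)$ is onto. Indeed, a functional that annihilates its image is a distributional harmonic form on $D$ supported in $D_0$, and it vanishes by unique continuation. Surjectivity is an open condition, which gives (3).
\end{proof}

\subsection{The moduli spaces}

\begin{notation}\label{not:Moduli}
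Fix $N$. Choose a connected smooth hypersurface $Y\subset Z_N$ that is dual to a generator of $H^1(Z_N;\Z)$ and misses the defects, so that it can also be viewed in $Z$. Lift a collar $Y\times[0,1]$, also missing the defects, to $\wh Z_N$. It has a left side and a right side, and we orient $Y$ as the boundary of the left side. By Lemma~\ref{lem:rho}, we can name the sides so that
\begin{equation}\label{eq:rho}
\rho(Y)>11 .
\end{equation}
Let $\tau\colon\wh Z_N\to\R$ be a smooth function that increases by $1$ under the deck transformation moving to the right.

Since $\pi_1(\wh Z_N)=\Z_3$, there are two flat connections, $\theta$ and $\alpha=\nu\oplus\nu^{-1}$. We use Sobolev norms with weight $e^{\delta|\tau|}$ for a small $\delta>0$, and the correspondingly weighted $\ell^2$ norm for $s$. Let $\B$ be the space of configurations of charge one that are asymptotic to $\theta$ at both ends in $L^2_{4,\delta}$, modulo gauge transformations asymptotic to constants. Let $\M\subset\B$ be the set of solutions.

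For $y\in Y\times(0,1)$ and small $\lambda>0$, let $A_{y,\lambda}\in\B$ be obtained by grafting the standard instanton of scale $\lambda$ onto $\theta$ at $y$, with $s=0$. It is trivial outside a small ball around $y$.
\end{notation}

For the usual equation, the next statement is part of the theory in~\cite{Taubes,DK}. Appendix~\ref{sec:Appendix} treats the extra term $\Phi$. We allow the periodic metric to be changed in a small ball of $\wh E'$.

\begin{proposition}\label{prop:Package}
The following assertions hold.
\begin{enumerate}
\item A finite-energy solution converges exponentially to $\theta$ or $\alpha$ at each end, and its deformation operator is Fredholm. Its charge lies in $\frac13\Z$, is an integer if both limits are $\theta$, and is positive unless the solution is flat.
\item Consider a sequence in $\M$ with $\En(D)\leq\varepsilon$ and $\|a\|_{L^2_5}+|s|\leq\eta/2$ on every defect. A subsequence converges, modulo bubbling, to a chain of solutions. The chain consists of the limit on compact sets and finitely many limits of translates. Consecutive members have matching flat limits, the two outer limits are $\theta$, and the charges of the members and bubbles add up to $1$. If the limit on compact sets has charge one without counting bubbles, the convergence takes place in $\B$.
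\item The space $\B$ is a Banach manifold of irreducible configurations, and $\M$ is the zero set of a Fredholm section of index $5$ with orientable determinant line.
\item For small $\lambda_0$, a small perturbation of the family $A_{y,\lambda}$ embeds $Y\times(0,1)\times(0,2\lambda_0)$ as an open set of regular points of $\M$, called the \emph{collar}. Every sequence in $\M$ that converges to $\theta$ with a bubble in $Y\times(0,1)$ eventually lies in the collar.
\end{enumerate}
\end{proposition}

\subsection{Solutions from $\theta$ to $\alpha$}
Let $\mathcal D$ be the deformation operator of a solution on the weighted spaces. It consists of the linearisation of~\eqref{eq:ASD} and the weighted Coulomb condition. Its index is the expected dimension of the space of solutions modulo decaying gauge transformations.

\begin{lemma}\label{lem:Index}
A solution of charge $\kappa$ with left limit $\theta$ and right limit $\alpha$ satisfies
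\[
\ind\mathcal D\leq8\kappa+2-\rho(Y).
\]
\end{lemma}
\begin{proof}
Changing $\mathcal D$ by a compact operator, we may assume that $s=0$, and that the connection equals $\theta$ to the left of $Y\times[0,1]$ and $\alpha$ to its right. Choose a smooth $P$ over $B\Z_3$ with $\partial P=3Y$. Form three manifolds with connections:
\begin{itemize}
\item $P_+$ is $P$ with three copies of the right side of $\wh Z_N$ attached, with the flat connection $\alpha$;
\item $P_-$ is $-P$ with three copies of the left side attached, with the connection $\theta$;
\item the double of $P$ carries $\alpha$ on $P$ and $\theta$ on $-P$, joined by three copies of the reverse of the given path of connections on $Y$.
\end{itemize}
Let $I_\pm$ be the index on $P_\pm$. On the double, the index is $-24\kappa-3\chi(P)$ by the Atiyah--Singer theorem. Excision along $Y$, as in~\cite[\S7.1]{DK}, gives
\begin{equation}\label{eq:Excision}
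3\ind\mathcal D=I_++I_-+24\kappa+3\chi(P).
\end{equation}

Let $\bar P_\pm$ be the topological manifolds defined in the same way from $\wh Z$, that is, without the summands $Q$. Take cohomology with coefficients in the flat adjoint bundle. We assert that
\begin{equation}\label{eq:Upper}
I_\pm\leq\dim H^1_c(\bar P_\pm)-b^+(\bar P_\pm).
\end{equation}
Let $(b,s)$ lie in the kernel. Then $db-\Phi$ is anti-self-dual and its square integrates to zero, so $db=\Phi$. Pairing with the $\omega_i^*$ gives $s=0$, so $b$ is closed. Each end has the cohomology of $L$, which vanishes in degrees $1$ and $2$. Far along the ends, $b$ is therefore the derivative of a unique decaying section, and so it defines a class in $H^1_c$. If that class is zero, the Coulomb condition forces $b=0$.

For the cokernel, take closed compactly supported forms that span a maximal positive subspace of $H^2_c(\bar P_\pm)\subset H^2_c(P_\pm)$. They pair trivially with the $\omega_i$. Suppose a non-zero form $h$ in this span satisfied $h^+=(db-\Phi)^+$. Then $h-db+\Phi$ would be anti-self-dual with positive square, which is impossible. This proves~\eqref{eq:Upper}.

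Let $e_\pm$ be the dimension of the space of parallel sections over the ends, so $e_+=3$ and $e_-=9$. Write $\chi_{\ad}$ and $\sigma_{\ad}$ for the twisted Euler characteristic and signature. The exact sequence of the ends shows that the intersection form is non-degenerate and that $\dim H^1_c=b_1+e_\pm-b_0$. Since $\dim H^1_c=b_3$ by duality, the right side of~\eqref{eq:Upper} equals
\[
\tfrac12\big(e_\pm-\chi_{\ad}(\bar P_\pm)-\sigma_{\ad}(\bar P_\pm)\big).
\]

The intersection forms of $\wh Z$ vanish, so Novikov additivity gives
\[
\sigma_{\ad}(\bar P_+)=\sigma(P)+2\sigma_\nu(P),\qquad\sigma_{\ad}(\bar P_-)=-3\sigma(P).
\]
Put $\zeta=e^{2\pi i/3}$. The $\nu$-twisted chain complex of $\bar P_+$ is free over the principal ideal domain $\Z[\zeta]$, and its homology is finitely generated by Mayer--Vietoris. Modulo $1-\zeta$ it becomes the untwisted complex over $\Z_3$. Hence $\chi_{\ad}(\bar P_\pm)=3\chi(\bar P_\pm)$. Finally, $\chi(\bar P_+)+\chi(\bar P_-)=2\chi(P)+3\chi(L)=2\chi(P)$. Altogether,
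\[
I_++I_-\leq6-3\chi(P)-3\rho(Y),
\]
and the lemma follows from~\eqref{eq:Excision}.
\end{proof}

Homotope $f|_{L^\circ\times S^1}$ to a smooth map into the interior of $E'$, independent of $N$. We write $f\colon L^\circ\times\R\to\wh E'$ for its lift, and $f_v=f(\cdot,v)$ for $v\in\R$.

\begin{proposition}\label{prop:Empty}
After an arbitrarily small change of the metric in a ball of $\wh E'$, there is no finite-energy solution of charge at most $1$ with left limit $\theta$ and right limit $\alpha$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:Index} and~\eqref{eq:rho}, such a solution has negative index. By the Sard--Smale theorem, it suffices to show that the linearisation is onto when the metric is allowed to vary. Let $\xi$ annihilate its image, and let $\Omega\subset\wh Z_N$ be the complement of all the copies of $D_0$. On the connected open set $\Omega$, the connection is anti-self-dual and $d_A^*\xi=0$.

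Suppose that $\xi|_\Omega\neq0$. The Freed--Uhlenbeck argument and unique continuation~\cite[\S\S4.3.4--4.3.5]{DK} then show that $A|_\Omega$ is flat, or that it preserves a real line subbundle of the adjoint bundle. The first case is impossible, because $f_v^*A$ tends to $\theta$ as $v\to-\infty$ and to $\alpha$ as $v\to+\infty$.

In the second case, the line bundle pulls back trivially to $L^\circ\times\R$, since $H^1(L^\circ;\Z_2)=0$. Its orthogonal complement is then a complex line bundle with a connection. This connection tends to the trivial one at the left end and to $\nu^{\pm2}$ at the right end. These flat line bundles have different Chern classes in $H^2(L^\circ;\Z)=\Z_3$, a contradiction.

So $\xi$ is supported in the copies of $D_0$, and it vanishes by Lemma~\ref{lem:Local}(3).
\end{proof}

\section{Obstructing smooth structures}\label{sec:Proof}

This section counts the ends of a cut-down of $\M$ modulo $3$. We first single out the configurations that are not visible near $\wh E'$.

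\begin{definition}
Fix a small $\varepsilon_0>0$, depending only on $L^\circ$. A connection on $L^\circ$ is \emph{nearly trivial} if its connection form has $C^0$ norm less than $\varepsilon_0$ in some trivialisation. We choose $\varepsilon_0$ so that any two such trivialisations differ by a nearly constant map, and so that no connection near $\alpha$ is nearly trivial. Set
\[
\mathcal O=\{(A,v)\in\B\times\R\mid f_v^*A\text{ is nearly trivial}\}.
\]
This set is open, and its complement is proper over $\B$. A configuration $A$ is \emph{distant} if $\{A\}\times\R\subset\mathcal O$. Distant configurations form an open set $\B_0\subset\B$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
Recall that we assume $X(W)$ to be smooth. For each $N$, perturb the metric on $\wh Z_N$ as in Proposition~\ref{prop:Empty}. We keep the perturbation small enough that the local elliptic estimates hold with constants independent of $N$.

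\begin{claim}\label{cl:Small}
If $N$ is large, every element of $\M\sm\B_0$ satisfies $\En(D)\leq\varepsilon$ and $\|a\|_{L^2_5}+|s|\leq\eta/2$ on every defect.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:Small}]
The kernel of $\pi_1(L^\circ)\to\Z_3$ is normally generated by finitely many loops. Their images under $f_v$ bound discs of uniformly bounded size in $\wh E'$. So if the energy of a solution on $\wh V_1$ is small enough, every $f_v^*A$ is very close to $\theta$ or to $\alpha$. By continuity in $v$ it is always close to $\theta$, and the solution is distant. Hence there is an $\varepsilon_1>0$, independent of $N$, such that $\En(\wh V_1)\geq\varepsilon_1$ on $\M\sm\B_0$.

By Lemma~\ref{lem:Local}(2), the total energy is at most $2$. Proposition~\ref{prop:Charge} gives a region $V$ with $\kappa(V)$ within $C/N$ of an integer. This region contains $\wh V_1$ and misses the defects. Therefore
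\[
\kappa(V)\geq\varepsilon_1,\qquad 1-\kappa(V)=\kappa(\wh Z_N\sm V)\geq\tfrac12\En(\wh Z_N\sm V)\geq0 .
\]
For large $N$ the integer must be $1$, and so $\En(\wh Z_N\sm V)\leq2C/N$. The claim follows from Lemma~\ref{lem:Local}(1), whose constants are independent of $N$.
\end{proof}

Fix such an $N$. Let $\psi\colon\wh Z_N\to[0,1]$ equal $1$ to the left of $Y\times[0,1]$, equal $0$ to its right, and be linear in between. Set
\[
e(A)=\frac1{8\pi^2}\int\psi\Tr(F_A\wedge F_A),\qquad\mathcal K=\Big\{A\in\M\sm\B_0\;\Big|\;e(A)=\tfrac16\Big\}.
\]

\begin{claim}\label{cl:Compact}
Every sequence in $\mathcal K$ has a subsequence that either converges in $\mathcal K$, or lies in the collar with scale tending to zero.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:Compact}]
By Claim~\ref{cl:Small}, Proposition~\ref{prop:Package}(2) applies. Charge is non-negative on each defect and pointwise outside the defects. So at most $\frac16$ of it escapes to the left, and at most $\frac56$ escapes to the right. A non-flat member of the chain, or a bubble, has charge at least $\frac13$. Thus nothing escapes to the left. The limit on compact sets therefore has left limit $\theta$, and it has positive charge when bubbles are counted.

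If this limit has a bubble, the bubble takes all the charge. It then lies at a point where $\psi=\frac16$, and the sequence enters the collar. Otherwise, the right limit is not $\alpha$, by Proposition~\ref{prop:Empty}. So it is $\theta$, the charge is $1$, and the sequence converges in $\B$. The limit lies in the closed set $\mathcal K$.
\end{proof}

\begin{claim}\label{cl:Classes}
There are classes $x_j\in H^{3-j}(\B,\B_0;\Z_3)$, for $j=1,2$, such that $x_1\cup x_2$ evaluates non-trivially on the $3$-cycle $\{A_{y,\lambda}\mid y\in Y\times\{\frac12\}\}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:Classes}]
Let $\mathbb E\to\B\times\wh Z_N$ be the universal $SO(3)$-bundle. Fix a point $*\in L^\circ$ and put $f'(z,v)=f(*,v)$. Consider the two bundles $f^*\mathbb E$ and $f'^*\mathbb E$ over $\B\times\R\times L^\circ$. For $(A,v)\in\mathcal O$, each trivialisation in which $f_v^*A$ is small identifies them over $L^\circ$. Any two of these identifications are close, so they patch to an isomorphism over $\mathcal O\times L^\circ$.

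The difference of the first Pontryagin classes thus lifts to $H^4\big((\B\times\R,\mathcal O)\times L^\circ\big)$. Since the complement of $\mathcal O$ is proper over $\B$, we can integrate over $\R$. This gives a class in $H^3\big((\B,\B_0)\times L^\circ\big)$. Let $x_j$ be its slant product with a generator $z_j$ of $H_j(L^\circ;\Z_3)$.

Now restrict to the family $A_{y,\lambda}$. Outside a neighbourhood of the diagonal in $Y\times\wh Z_N$, the connections are trivial and $\mathbb E$ is pulled back from $Y$. For large $|v|$, this induces the isomorphism above. The grafted instanton has charge one, so the relative Pontryagin class is $-4$ times the Thom class of the diagonal. The term coming from $f'$ vanishes after the slant product, because $f'$ is constant on $L^\circ$. Consequently, up to sign, $x_j$ restricts on $Y$ to the Poincar\'e dual of the locally finite cycle $f(z_j\times\R)$.

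These duals can be computed in $\wh Z$. The proper degree one map $L\times\R\to\wh Z$ is an isomorphism on cohomology, so they correspond to generators of $H^2(L;\Z_3)$ and $H^1(L;\Z_3)$. By Poincar\'e duality in $L$, their product generates $H^3(\wh Z;\Z_3)$. The class of $Y$ generates $H_3(\wh Z)$, and the claim follows.
\end{proof}

We can now finish the proof. Delete from $\M$ the part of the collar where $\lambda<\lambda_0$. By Claim~\ref{cl:Compact}, what remains of $\mathcal K$ is compact. Its non-regular points form a compact set away from the collar. Fredholm sections are locally proper. So a small finite-dimensional perturbation, supported near these points, makes the zero set regular along $\{e=\frac16\}\sm\B_0$ and keeps this part of it compact.

Let $\mathcal N$ be the set of regular points of the perturbed, truncated zero set at which $|e-\frac16|<\frac1{12}$. It is an oriented $5$-manifold, and its boundary is an open subset of $Y\times(0,1)\times\{\lambda_0\}$. Let $x_3$ be the pullback under $e$ of the generator of $H^1(\R,\R\sm\{\frac16\};\Z_3)$. The product $x_1\cup x_2\cup x_3$ is supported on $\{e=\frac16\}\sm\B_0$, so it defines a class in $H^4_c(\mathcal N;\Z_3)$. By Stokes' theorem,
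\[
\langle x_1\cup x_2\cup x_3,[\partial\mathcal N]\rangle=0 .
\]
On the collar, $e$ converges uniformly to $\psi(y)$ as $\lambda\to0$. For small $\lambda_0$, the restriction of $x_3$ to $Y\times(0,1)\times\{\lambda_0\}$ is therefore Poincar\'e dual to $\pm Y$. So the left side equals $\pm\langle x_1\cup x_2,[Y]\rangle$, which is non-zero by Claim~\ref{cl:Classes}. This contradiction shows that $X(W)$ is not smoothable.
\end{proof}

\appendix
\section{Analysis on periodic ends}\label{sec:Appendix}

This appendix proves Proposition~\ref{prop:Package}. We follow the arguments for the usual equation and supply the inputs that the term $\Phi$ affects. Here $N$ is fixed, and constants may depend on it.

\subsection*{Decay and compactness}
Let $Y_n$ be the translates of $Y$, and let $T_n$ be the region between $Y_n$ and $Y_{n+1}$. Since $\pi_1(\wh Z_N)=\Z_3$, there is an $m$ such that the image of $\pi_1(T_{n-1}\cup T_n)$ in $\pi_1(T_{n-m+1}\cup\dots\cup T_{n+m-1})$ injects into $\Z_3$. Let $\En_n$ be the energy of a solution on $T_{n-m}\cup\dots\cup T_{n+m}$.

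Suppose that $\En_n$ is small. Lemma~\ref{lem:Local}(1) and the usual local estimates bound $s$, the curvature and its derivatives by $C\En_n^{1/2}$ away from the two outer blocks. Representations of a finite group are infinitesimally rigid. So on $T_{n-1}\cup T_n$ the connection is gauge equivalent to $\theta+b$ or $\alpha+b$, with $\|b\|_{L^2_5}\leq C\En_n^{1/2}$. The Chern--Simons invariant of $A|_{Y_n}$ then differs from that of the flat connection by at most $C\En_n$.

If $\En_n$ is small for all $p\leq n\leq q$, these gauges patch together, and the flat connection is the same for all $n$. By Lemma~\ref{lem:Local}(2) and Stokes' theorem,
\[
\En(T_p\cup\dots\cup T_{q-1})\leq2\,\kappa(T_p\cup\dots\cup T_{q-1})\leq C(\En_p+\En_q).
\]
Apply this to nested intervals. It shows that the energy decays exponentially away from the ends of $[p,q]$, at a uniform rate. We take $\delta$ smaller than the resulting decay rate of $b$.

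Finite-energy solutions therefore converge exponentially to flat connections. Modulo $\Z$, the charge is the difference of the Chern--Simons invariants of the limits on $Y$. These lie in $\frac13\Z$, because $3Y$ bounds over $B\Z_3$. Positivity follows from Lemma~\ref{lem:Local}.

For (2), the hypothesis gives convergence on the defects, with a limit that is again a configuration. Uhlenbeck's theorem applies elsewhere. Only boundedly many $\En_n$ fail to be small, and translating to those places produces the members of the chain. The decay estimate shows that no charge is lost between them. It also gives convergence in the weighted norm when no charge bubbles or escapes.

\subsection*{Linear theory}
For a unitary character $\mu$ of $\pi_1(Z_N)=\Z_3\times\Z$, consider the following complex on the closed manifold $Z_N$:
\[
\Omega^0(\mu)\xrightarrow{\ (d,0)\ }\Omega^1(\mu)\oplus S\xrightarrow{\ (b,s)\mapsto(db-\Phi)^+\ }\Omega^+(\mu).
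\]
Here $S$ is the space of parameters, of dimension $\sum b^+(Q)$. We have $\frac12(\chi+\sigma)(Z_N)=\sum b^+(Q)$, so the complex has Euler characteristic zero. As in the proof of Lemma~\ref{lem:Index}, a cocycle $(b,s)$ has $s=0$ and $db=0$. Its first cohomology is thus $H^1(Z_N;\mu)$. It follows that the complex is acyclic for $\mu\neq1$, and that its second map is onto for every $\mu$.

The complexified adjoint bundles of $\theta$ and $\alpha$ are sums of characters. The Fourier--Laplace transform~\cite[\S3]{Taubes} converts their deformation complexes on $\wh Z_N$ into holomorphic families of the complexes above, indexed by $z\in\C^*$. These are acyclic on the unit circle, except at $z=1$. By analytic Fredholm theory, they are acyclic on $|z|=e^{\pm\delta}$ for all small $\delta>0$. Patching parametrices shows that $\mathcal D$ is Fredholm, and the same applies on the manifolds $P_\pm$. This completes (1).

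At $\theta$, the second map is onto along the whole unit circle, so it has a holomorphic right inverse on a thin annulus. On $\wh Z_N$, this gives one right inverse that is bounded for both weights $e^{\pm\delta\tau}$, and hence for $e^{\delta|\tau|}$. The kernel of $\mathcal D$ is $H^1_c(\wh Z_N;\mathfrak{su}(2))\cong\R^3$, which comes from asymptotically constant gauge transformations. So $(\theta,0)$ is a regular solution and is isolated modulo gauge. This persists under a small change of metric.

Suppose that a configuration in $\B$ reduced to $U(1)$. Its curvature would define a class in $H^2_c(\wh Z_N;\R)=\bigoplus H^2(Q;\R)$. The periods of this class are integers of size $O(\eta)$, so they vanish if $\eta$ was chosen small enough. The charge would then be zero. Hence all configurations in $\B$ are irreducible. By excision, $\ind\mathcal D=8+3$ on $\B$. Dividing by the constants $SU(2)\times SU(2)$ at the two ends leaves index $5$.

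\subsection*{Orientation and the collar}
Along a loop in $\B$, we may deform the operators so that $s=0$ and the connections are trivial outside a compact set. The parameters at the finitely many defects in that set form a sum of $SO(3)$-bundles over the loop. These are oriented, so they can be discarded. Excision then identifies the determinant line with that of a loop of $SU(2)$-connections on a closed $4$-manifold, which is orientable by~\cite{Don87}. This proves (3).

Assertion (4) is the Taubes--Donaldson collar theorem; see \cite[\S\S7.2, 7.3, 8.2]{DK}, and~\cite{Taubes} for periodic ends. It describes the charge one solutions near a bubble on the trivial connection, when the latter is regular and isolated. Its proof consists of estimates on a small ball around the bubble, together with three inputs from the rest of the manifold:
\begin{itemize}
\item a bounded right inverse for the linearised equation at the trivial solution;
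\item a quadratic estimate for the non-linear terms;
\item convergence, in the chosen norm, of bubbling sequences away from the bubble.
\end{itemize}
Near $Y\times[0,1]$ our equation is the usual one, so the estimates on the ball are unchanged. The right inverse was constructed above. The only new non-linear term is $\Phi(A,s)-\Phi(\theta,s)$. On each defect it is smooth, linear in $s$ and zero at $A=\theta$. It therefore satisfies a quadratic estimate, uniformly over the finite list of models. The third input follows from the uniform decay estimate and Lemma~\ref{lem:Local}(1). This proves (4). \qed

\begin{thebibliography}{Don87}

\bibitem[Aus90]{Austin} D.~M. Austin. $SO(3)$-instantons on $L(p,q)\times\R$. \emph{J. Differential Geom.} 32 (1990), 383--413.

\bibitem[BKR26]{K3} R.~\.I. Baykur, R.~Kirby and D.~Ruberman, editors. \emph{K3: a new problem list in low-dimensional topology}. American Mathematical Society, 2026.

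\bibitem[CG78]{CassonGordon} A.~J. Casson and C.~McA. Gordon. On slice knots in dimension three. \emph{Proc. Sympos. Pure Math.} 32, Part 2 (1978), 39--53.

\bibitem[CG26]{ConwayGalvin} A.~Conway and D.~Galvin. Non-smoothable surfaces in the 4-sphere. arXiv:2603.22202.

\bibitem[Don83]{Don83} S.~K. Donaldson. An application of gauge theory to four dimensional topology. \emph{J. Differential Geom.} 18 (1983), 279--315.

\bibitem[Don86]{Don86} S.~K. Donaldson. Connections, cohomology and the intersection forms of 4-manifolds. \emph{J. Differential Geom.} 24 (1986), 275--341.

\bibitem[Don87]{Don87} S.~K. Donaldson. The orientation of Yang--Mills moduli spaces and 4-manifold topology. \emph{J. Differential Geom.} 26 (1987), 397--428.

\bibitem[DK90]{DK} S.~K. Donaldson and P.~B. Kronheimer. \emph{The geometry of four-manifolds}. Oxford University Press, 1990.

\bibitem[FS85]{FS} R.~Fintushel and R.~J. Stern. Pseudofree orbifolds. \emph{Ann. of Math.} 122 (1985), 335--364.

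\bibitem[Fre82]{Freedman} M.~H. Freedman. The topology of four-dimensional manifolds. \emph{J. Differential Geom.} 17 (1982), 357--453.

\bibitem[FQ90]{FQ} M.~H. Freedman and F.~Quinn. \emph{Topology of 4-manifolds}. Princeton University Press, 1990.

\bibitem[Fur90]{Furuta} M.~Furuta. $\Z_a$-invariant $SU(2)$ instantons over the four sphere. In \emph{Geometry of low-dimensional manifolds 1}, London Math. Soc. Lecture Note Ser. 150, 1990.

\bibitem[Gil81]{Gilmer} P.~M. Gilmer. Configurations of surfaces in 4-manifolds. \emph{Trans. Amer. Math. Soc.} 264 (1981), 353--380.

\bibitem[Hil02]{Hillman} J.~A. Hillman. \emph{Four-manifolds, geometries and knots}. Geom. Topol. Monogr. 5, 2002.

\bibitem[Kat04]{Kato} T.~Kato. ASD moduli spaces over four-manifolds with tree-like ends. \emph{Geom. Topol.} 8 (2004), 779--830.

\bibitem[Kug84]{Kuga} K.~Kuga. Representing homology classes of $S^2\times S^2$. \emph{Topology} 23 (1984), 133--137.

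\bibitem[Rub83]{Ruberman} D.~Ruberman. Doubly slice knots and the Casson--Gordon invariants. \emph{Trans. Amer. Math. Soc.} 279 (1983), 569--588.

\bibitem[Rud84]{Rudolph} L.~Rudolph. Some topologically locally-flat surfaces in the complex projective plane. \emph{Comment. Math. Helv.} 59 (1984), 592--599.

\bibitem[Tan17]{Taniguchi} M.~Taniguchi. Instantons for 4-manifolds with periodic ends and an obstruction to embeddings of 3-manifolds. arXiv:1707.08555.

\bibitem[Tau87]{Taubes} C.~H. Taubes. Gauge theory on asymptotically periodic 4-manifolds. \emph{J. Differential Geom.} 25 (1987), 363--430.

\bibitem[Wei99]{Weinberger} S.~Weinberger. Higher $\rho$-invariants. \emph{Contemp. Math.} 231 (1999), 315--320.

\end{thebibliography}
\end{document}
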